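\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Eu}{\mathsf{N}}

\title{Genus expansion of Littlewood--Richardson coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an asymptotic formula for individual Littlewood--Richardson coefficients. Suppose that three Young diagrams of comparable sizes lie, after rescaling, in a fixed small neighborhood of the Logan--Shepp--Vershik--Kerov curve. Then their coefficient is an explicit product of dimensions times $\exp(n\F_0+\F_1+n^{-1}\F_2+\cdots)$, where each $\F_g$ is an analytic function of the free cumulants of the diagrams. The expansion is uniform and holds for every such triple. The number of standard tableaux of a skew shape has an expansion of the same kind. As the main tool we show that the genus expansion of Kerov polynomials remains valid after summation over all cycle types, on a complex domain of macroscopic size. This follows from a first--order equation for Schur functions in which the large parameter does not appear.
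\end{abstract}

\maketitle

\section{Introduction}

\subsection{Multiplicities for large symmetric groups}
Let $\lambda,\mu,\nu$ be Young diagrams with $n_1$, $n_2$ and $n=n_1+n_2$ boxes. The Littlewood--Richardson coefficient $c^\nu_{\lambda\mu}$ is the multiplicity of $[\nu]$ in the representation of $S_n$ induced from $[\lambda]\otimes[\mu]$. The combinatorial rule for this number says little about its size when the diagrams are large.

Asymptotic representation theory has mostly studied averages instead. One chooses $\nu$ at random, with probability proportional to $c^\nu_{\lambda\mu}d_\nu$, where $d_\nu$ is the dimension. Biane \cite{Bi} proved that $\nu$ has a limit shape, given by free convolution. \'Sniady \cite{Sn1} organized the corrections to Biane's character formula according to the genus of a surface, and used this to prove that the fluctuations of $\nu$ are Gaussian \cite{Sn2}.

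Much less is known about a single coefficient. Pak, Panova and Yeliussizov \cite{PPY} showed that the largest one is $\binom{n}{n_1}^{1/2}e^{-O(\sqrt n)}$. Large deviation methods \cite{BGH,NS} treat these coefficients and their random matrix analogue with precision $e^{o(n)}$. The situation is similar for the number $d_{\nu/\lambda}$ of standard skew tableaux. Its exponential growth rate is known \cite{MPT}, while the asymptotic expansion in \cite{DF} requires $|\lambda|=o(|\nu|^{1/3})$. To our knowledge, neither $c^\nu_{\lambda\mu}$ nor $d_{\nu/\lambda}$ has been determined up to a factor $1+o(1)$ on any open set of macroscopic shapes. In this article we do so, to all orders, in a neighborhood of the shape of a Plancherel--typical diagram.

\subsection{The main technical problem: cancellations}
Let $\hat\chi^\lambda=\chi^\lambda/d_\lambda$. We have
\begin{equation}\label{eq:sum}
c^\nu_{\lambda\mu}=\frac{d_\lambda d_\mu d_\nu}{n_1!\,n_2!}\,L,\qquad
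L=\sum_{\sigma_1\in S_{n_1},\ \sigma_2\in S_{n_2}}
\hat\chi^\lambda(\sigma_1)\,\hat\chi^\mu(\sigma_2)\,\hat\chi^\nu(\sigma_1\sigma_2).
\end{equation}
The identity contributes $1$ to $L$, yet $L$ can be exponentially large or exponentially small. The genus expansion of \cite{Sn1} concerns one fixed cycle type, whereas here permutations which move a positive fraction of the points matter. Character bounds such as \cite{FS,Te} apply to these permutations, but cannot see the cancellations between them.

\subsubsection{The first main result: genus expansion for all cycle types at once}
We collect all values of $\hat\chi^\lambda$ in one generating polynomial $S_\lambda(t_1,t_2,\dots)$. Theorem \ref{thm:S} states that $S_\lambda$ has no zeros in a complex ball which does not shrink as $n$ grows, and that in this ball
$$\log S_\lambda\sim nF_0+F_1+n^{-1}F_2+\cdots.$$
The part of $F_0$ which is linear in $t$ is Biane's formula. The linear part of $F_1$ is the genus one term computed in \cite{Sn1}.

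\subsubsection{The second main result: asymptotics of the coefficients}
Theorem \ref{thm:main} states that if the three rescaled diagrams are $\epsilon$--close to the Logan--Shepp--Vershik--Kerov curve, then
\begin{equation}\label{eq:intro}
c^\nu_{\lambda\mu}=\frac{d_\lambda d_\mu d_\nu}{n_1!\,n_2!}\,
\exp\Big(n\F_0+\F_1+\frac{\F_2}{n}+\dots+\frac{\F_{g}}{n^{g-1}}+O(n^{-g})\Big)
\end{equation}
for every $g\ge1$. The number $\epsilon>0$ does not depend on $n$, and nothing is assumed about the microscopic structure of the diagrams. The dimensions are given by the hook formula, and each $\F_g$ is an analytic function of $n$--independent data of the shapes: for fixed $n_1/n$, it is a convergent power series in their free cumulants.

\subsection{Applications}
All coefficients covered by \eqref{eq:intro} are positive. The probability of $\nu$ in the induced representation equals $L\,d_\nu^2/n!$, so \eqref{eq:intro} is a local limit theorem behind the results of \cite{Bi,Sn2}, and it extends into the range of large deviations. For Plancherel--typical triples it becomes a closed formula (Corollary \ref{cor:typical}). The same theorem covers $d_{\nu/\lambda}$ with $|\lambda|$ proportional to $|\nu|$, and products with several factors.

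\subsection{Overview of the article}
Section \ref{sec:prelim} fixes the notation. In Section \ref{sec:first} we prove the first main result, assuming a Claim about two--variable specializations of Schur functions. In Section \ref{sec:second} we deduce the second main result. The Claim is proved in Section \ref{sec:proofs}. Section \ref{sec:final} discusses related methods and the limits of our results.

\section{Preliminaries}\label{sec:prelim}

\subsection{Young diagrams and free cumulants}
For $\lambda\vdash n$ we put $\gamma=\sqrt n$ and $\hbar=1/\gamma$. Let $\omega_\lambda$ be the profile of $\lambda$, rescaled so that a box of content $c$ lies over the point $\hbar c$. The Cauchy transform of the rescaled transition measure is
\begin{equation}\label{eq:G}
G_\lambda(u)=\frac1u\exp\int\frac{\omega_\lambda(s)-|s|}{2(u-s)^2}\,ds .
\end{equation}
Let $\lambda-y$ denote $\lambda$ with the corner of content $y$ removed. Then \cite{Ke}
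\begin{equation}\label{eq:cotransition}
u-\frac1{G_\lambda(u)}=\sum_y\frac{q_y}{u-\hbar y},\qquad q_y=\frac{d_{\lambda-y}}{d_\lambda}.
\end{equation}
The inverse function of $G_\lambda$ near infinity is $K(z)=1/z+R(z)$, where $R(z)=\sum_{k\ge1}R_{k+1}z^k$. The $R_k$ are the free cumulants of the rescaled diagram, and $R_2=1$. Given $r_*<1$, we write
$$\RR(\lambda)=(R_3,R_4,\dots),\qquad \|\RR\|=\sum_{k\ge2}|R_{k+1}|\,r_*^k .$$

Let $\Omega$ be the Logan--Shepp--Vershik--Kerov curve. It satisfies $G_\Omega(z+1/z)=z$ for $0<|z|<1$, so it corresponds to $\RR=0$. We say that $\lambda$ is \emph{$\epsilon$--close} if
$$\sup_s|\omega_\lambda(s)-\Omega(s)|\le\epsilon\qquad\text{and}\qquad \lambda_1,\lambda_1'\le(2+\epsilon)\sqrt n .$$
For each $\epsilon>0$, a Plancherel random diagram is $\epsilon$--close with probability tending to one \cite{LS,VK}.

\begin{lemma}\label{lem:close}
For every $\delta>0$ and $r_*<1$ there is $\epsilon>0$ such that all large $\epsilon$--close diagrams satisfy $\|\RR(\lambda)\|\le\delta$ and $d_\lambda^2\ge e^{-\delta n}n!$.
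\end{lemma}
\begin{proof}
By \eqref{eq:G}, as $\epsilon\to0$ we have $G_\lambda\to G_\Omega$ uniformly outside each neighborhood of $[-2,2]$. Since $G_\Omega$ is conformal onto the unit disc, $R(z)\to z$ uniformly on compact subsets of this disc. Next, $-\frac1n\log(d_\lambda^2/n!)$ differs by $o(1)$ from the hook integral of $\omega_\lambda$ \cite{LS,VK}. This integral vanishes at $\Omega$, and it is continuous for uniform convergence of profiles which equal $|s|$ outside a fixed interval.
\end{proof}

\subsection{The generating function of characters}
We regard the Schur function $s_\lambda$ as a polynomial in the power sums $p_1,p_2,\dots$. For a partition $\rho$ let
$$\Sigma_\rho(\lambda)=n(n-1)\cdots(n-|\rho|+1)\,\hat\chi^\lambda(\rho\cup1^{n-|\rho|}).$$
By the Frobenius formula,
\begin{equation}\label{eq:Sdef}
S_\lambda(t):=\frac{s_\lambda(\gamma+\gamma t_1,\gamma t_2,\gamma t_3,\dots)}{s_\lambda(\gamma,0,0,\dots)}
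=\sum_\rho\frac{\hbar^{|\rho|-\ell(\rho)}\,\Sigma_\rho(\lambda)}{z_\rho}\,t_{\rho_1}t_{\rho_2}\cdots.
\end{equation}
The genus expansion of Kerov polynomials \cite{Sn1} shows that $\hbar^{|\rho|+\ell(\rho)}\Sigma_\rho$ is a universal polynomial in $\hbar^2$ and $\RR(\lambda)$. Given $r<1$, we write $\|t\|=\sum_k|t_k|r^{-k}$.

\subsection{The Fay identity}
Put $[z]=(z,z^2,z^3,\dots)$ and
$$T(z,w)=\frac{s_\lambda(p+[z]-[w])}{s_\lambda(p)},\qquad a(z,w)=\frac{T(z,w)}{T(z,0)\,T(0,w)} .$$
Schur functions are tau functions of the KP hierarchy, so they satisfy the Fay identity \cite{HB}:
\begin{equation}\label{eq:fay}
\frac{(z_1-z_2)(w_2-w_1)}{\prod_{i,j}(z_i-w_j)}\cdot
\frac{s_\lambda(p+[z_1]+[z_2]-[w_1]-[w_2])}{s_\lambda(p)}
=\det\left[\frac{T(z_i,w_j)}{z_i-w_j}\right]_{i,j=1}^2 .
\end{equation}

\subsection{Conventions}
The symbol $\oint$ includes the factor $1/2\pi i$. We write $X\sim\sum_j\hbar^jX_j$ if, for every $J$, the first $J$ terms approximate $X$ with error $O(\hbar^J)$, uniformly in all other data. Expansions in powers of $n$ are understood in the same way. Analytic maps between Banach spaces are meant in the usual complex sense.

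\section{The first main result: genus expansion of $S_\lambda$}\label{sec:first}

\begin{theorem}\label{thm:S}
Let $0<r<r_*<1$. There exist $\epsilon,\varrho_0>0$ and bounded analytic functions $F_g(\RR;t)$, $g\ge0$, on the domain $\|\RR\|<\varrho_0$, $\|t\|<\varrho_0$, with the following property. For every large $\epsilon$--close $\lambda\vdash n$, the polynomial $S_\lambda$ has no zeros in the ball $\|t\|<\varrho_0$, and in this ball
$$\log S_\lambda(t)\sim\sum_{g\ge0}n^{1-g}F_g(\RR(\lambda);t).$$
The functions $F_g(\RR(\lambda);\cdot)$ have real Taylor coefficients. Moreover $F_g(\RR;0)=0$ and
\begin{equation}\label{eq:F0}
F_0(\RR;t)=\sum_{k\ge1}\frac{R_{k+1}t_k}{k}-\sum_{k\ge1}\frac{t_k^2}{2k}+O\big(\|\RR\|\,\|t\|^2+\|t\|^3\big).
\end{equation}
\end{theorem}

It is essential for Section \ref{sec:second} that $r$ may be arbitrarily close to $1$.

\subsection{An equation without a large parameter}
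Let $D(\zeta)=\sum_kk\zeta^{k-1}\partial/\partial p_k$ and $\partial=D(0)=\partial/\partial p_1$.

\begin{proposition}\label{prop:flow}
The following identities of rational functions hold:
\begin{align}
\partial\log T(z,w)&=\Big(\frac1z-\frac1w\Big)\Big(1-\frac1{a(z,w)}\Big),\label{eq:dT}\\
D(z)D(\zeta)\log s_\lambda&=\frac1{(z-\zeta)^2}\left(\frac{a(z,\zeta)\,a(\zeta,z)}{a(z,z)\,a(\zeta,\zeta)}-1\right),\label{eq:hessian}\\
D(\zeta)\log a(z,w)&=\frac{zw}{(z-\zeta)(\zeta-w)}\,\frac{a(z,\zeta)a(\zeta,w)}{a(\zeta,\zeta)}\;
\partial\log\frac{a(z,\zeta)a(\zeta,w)}{a(z,w)a(\zeta,\zeta)}.\label{eq:flow}
\end{align}
\end{proposition}
\begin{proof}
Since $T(\zeta,\zeta)=1$, we have
$$B:=\frac{T(z,\zeta)T(\zeta,w)}{T(z,w)}=\frac{a(z,\zeta)a(\zeta,w)}{a(z,w)a(\zeta,\zeta)}.$$
Put $c(z,w)=\frac1{z-\zeta}+\frac1{\zeta-w}$. In \eqref{eq:fay} take $(z_1,w_1,z_2,w_2)=(z,w,\zeta+e,\zeta)$ and compare the constant terms of the Laurent expansions in $e$. This gives
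\begin{equation}\label{eq:DT}
D(\zeta)\log T(z,w)=c(z,w)(1-B).
\end{equation}
The case $\zeta=0$ is \eqref{eq:dT}. Dividing by $z-w$ and letting $w\to z$ gives \eqref{eq:hessian}.

Subtract from \eqref{eq:DT} its specializations at $w=0$ and at $z=0$. Since $c(z,w)=c(z,0)+c(0,w)$ and $a(z,0)=a(0,w)=1$, we get
$$D(\zeta)\log a(z,w)=-\frac{a(z,\zeta)a(\zeta,w)}{a(\zeta,\zeta)}
\left[\frac{c(z,w)}{a(z,w)}-\frac{c(z,0)}{a(\zeta,w)}-\frac{c(0,w)}{a(z,\zeta)}\right].$$
On the other hand, three applications of \eqref{eq:dT} give
$$\partial\log B=\frac{1/z-1/w}{a(z,w)}-\frac{1/\zeta-1/w}{a(\zeta,w)}-\frac{1/z-1/\zeta}{a(z,\zeta)}.$$
Term by term, the bracket equals $-\frac{zw}{(z-\zeta)(\zeta-w)}\,\partial\log B$. This proves \eqref{eq:flow}.
\end{proof}

Equation \eqref{eq:flow} involves $a$ alone, and each side contains exactly one derivative. It is therefore unchanged by the substitution $p=\gamma t$.

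\subsection{Initial data}
The following statement is proved in Section \ref{sec:proofs}.

\begin{claim}\label{claim}
Let $r_2<r_*<1$. There exist $\epsilon>0$ and bounded analytic maps $\ell_j(\RR)$, $b_j(\RR)$, defined on a ball around $\RR=0$, with values in the bounded analytic functions on $|z|,|w|<r_2$, such that the following holds. For every large $\epsilon$--close $\lambda$, at the point $p=(\gamma,0,0,\dots)$, the function $T$ has no zeros in this bidisc, and
$$\ell^{\rm in}:=\log a\sim\sum_j\hbar^j\ell_j(\RR(\lambda)),\qquad
b(z):=\hbar D(z)\log s_\lambda\sim\sum_j\hbar^jb_j(\RR(\lambda)).$$
Moreover $\ell_0(0)=-\log(1-zw)$ and $b_0(\RR)=R(z)/z$.
\end{claim}

\subsection{Proof of Theorem \ref{thm:S}}
Fix $r<r_1<r_2<r_*$ and $x_0=1-r_1/r_2$. Let $\mathcal B$ be the Banach algebra of bounded analytic functions on $|z|,|w|<r_1$. By the Claim, for small $\epsilon$ and large $n$ we have $\sup|\ell^{\rm in}|<M$, with $M$ depending only on $r_2$.

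Put $\hat t(\zeta)=\sum_kt_k\zeta^{-k}/k$. On the circle $|\zeta|=r$ we have $|\hat t|\le\|t\|$, and $\sum_kt_k\,\partial/\partial p_k=\oint\hat t(\zeta)D(\zeta)\,d\zeta$. Let $\ell(x,\sigma)$ be the Taylor series, at $x=\sigma=0$, of $\log a$ evaluated at
$$p=\gamma\,(1+x,0,0,\dots)+\gamma\sigma t.$$
Its coefficients belong to $\mathcal B$, because their denominators are products of $T(z,w)$, $T(z,0)$ and $T(0,w)$ taken at $x=\sigma=0$. By homogeneity of $s_\lambda$ and by \eqref{eq:flow},
\begin{equation}\label{eq:CK}
\partial_\sigma\ell=\mathcal M_t(\ell)\,\partial_x\ell,\qquad
\ell(x,0)(z,w)=\ell^{\rm in}\Big(\frac z{1+x},\frac w{1+x}\Big),
\end{equation}
where $\mathcal M_t(\ell)h$ is the function
$$\oint_{|\zeta|=r}\hat t(\zeta)\,zw\,e^{\ell(z,\zeta)+\ell(\zeta,w)-\ell(\zeta,\zeta)}\,
\frac{h(z,\zeta)+h(\zeta,w)-h(z,w)-h(\zeta,\zeta)}{(z-\zeta)(\zeta-w)}\,d\zeta .$$

For every $h\in\mathcal B$ the numerator of the fraction vanishes at $z=\zeta$ and at $w=\zeta$. By the maximum principle the fraction has norm at most $4\|h\|/(r_1-r)^2$ in $\mathcal B$. Hence $\mathcal M_t(\ell)$ is a bounded operator on $\mathcal B$, and its power series in $\ell$ is majorized by $C\|t\|e^{3\|\ell\|}$. The initial value in \eqref{eq:CK} is analytic and bounded by $M$ for $|x|<x_0$.

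We now use Cauchy's method of majorants. The system \eqref{eq:CK} determines the Taylor coefficients of $\ell$ recursively. Their norms are at most the corresponding coefficients of the solution of the scalar problem
$$\partial_\sigma y=C\|t\|e^{3y}\partial_xy,\qquad y(x,0)=\frac M{1-x/x_0}.$$
By the Cauchy--Kovalevskaya theorem $y$ is analytic near the origin, and it depends on $\sigma$ and $t$ only through $\sigma\|t\|$. So there is $\varrho_0>0$ such that the series $\ell(0,\sigma)$ converges uniformly for $|\sigma|\le2$, $\|t\|<\varrho_0$ and all initial data bounded by $M$. Its sum is a bounded analytic function of $(\ell^{\rm in},\sigma,t)$ which depends on neither $n$ nor $\lambda$.

The function $n^{-1}\log S_\lambda(\sigma t)$ vanishes at $\sigma=0$, and its first derivative there is $\oint\hat t\,b\,d\zeta$. By \eqref{eq:hessian} its second derivative is
\begin{equation}\label{eq:second}
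\oint\!\oint\hat t(z)\hat t(\zeta)\,
\frac{e^{\ell(z,\zeta)+\ell(\zeta,z)-\ell(z,z)-\ell(\zeta,\zeta)}-1}{(z-\zeta)^2}\,dz\,d\zeta,
\qquad\ell=\ell(0,\sigma).
\end{equation}
For any $\ell\in\mathcal B$ the numerator is symmetric in $z,\zeta$ and vanishes on the diagonal, so it vanishes there to second order. Thus \eqref{eq:second} is bounded and analytic. It follows that $\log S_\lambda(\sigma t)$ continues analytically to $|\sigma|<2$. In particular $S_\lambda(t)\ne0$, and
$$n^{-1}\log S_\lambda(t)=\oint\hat t\,b\,d\zeta+\mathcal H(\ell^{\rm in},t),$$
where $\mathcal H$ is a universal bounded analytic function which is $O(\|t\|^2)$.

Insert the expansions from the Claim and decrease $\varrho_0$ and $\epsilon$ if necessary. We get $n^{-1}\log S_\lambda\sim\sum_j\hbar^jF^{(j)}(\RR(\lambda);t)$ with bounded analytic $F^{(j)}$. For $\ell=-\log(1-zw)$ the fraction in \eqref{eq:second} is $-(1-z\zeta)^{-2}$. Together with $b_0=R(z)/z$, this gives \eqref{eq:F0} for $F^{(0)}$.

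Finally, replace each box of $\lambda$ by an $s\times s$ square. This preserves the rescaled profile and replaces $\hbar$ by $\hbar/s$. By \eqref{eq:Sdef}, each Taylor coefficient of $n^{-1}\log S_\lambda$ is a universal real polynomial in $\hbar^{2}$, $\hbar^{-2}$ and $\RR(\lambda)$. Letting $s\to\infty$ shows that $F^{(j)}(\RR(\lambda);\cdot)$ has real coefficients and vanishes for odd $j$. We put $F_g=F^{(2g)}$. \qed

\section{The second main result: asymptotics of multiplicities}\label{sec:second}

Let $\nu\vdash n$ and $\lambda^i\vdash n_i$ for $1\le i\le j$, with $n_0:=n-\sum_in_i\ge0$. The multiplicity of $[\lambda^1]\otimes\dots\otimes[\lambda^j]$ in the restriction of $[\nu]$ to $S_{n_1}\times\dots\times S_{n_j}$ is
$$\mathfrak m=\langle p_1^{n_0}s_{\lambda^1}\cdots s_{\lambda^j},s_\nu\rangle.$$
For $j=2$ and $n_0=0$ this is a Littlewood--Richardson coefficient. For $j=1$ it is $d_{\nu/\lambda^1}$. Put $\theta_i=n_i/n$, and for $k\ge2$ put
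$$\Theta_k=\sum_{i=1}^j\theta_i^k,\qquad
\alpha_k=\sum_{i=1}^j\theta_i^{(k+1)/2}R_{k+1}(\lambda^i),\qquad \beta_k=R_{k+1}(\nu).$$

\begin{theorem}\label{thm:main}
For every $\theta_*\in(0,\frac12]$ there exist $r_*<1$ and $\epsilon>0$ with the following property. Suppose that $\theta_1,\dots,\theta_j\in[\theta_*,1-\theta_*]$, that $\nu,\lambda^1,\dots,\lambda^j$ are $\epsilon$--close, and that $n$ is large. Then $\mathfrak m>0$ and
$$\log\frac{\mathfrak m\;n_1!\cdots n_j!}{d_\nu\,d_{\lambda^1}\cdots d_{\lambda^j}}\sim\sum_{g\ge0}n^{1-g}\F_g .$$
Each $\F_g$ depends only on the $\theta_i$ and on $\RR(\nu),\RR(\lambda^1),\dots,\RR(\lambda^j)$. It is a bounded analytic function of these sequences in a fixed ball around zero. If $\Delta$ is the largest of their norms, then
\begin{align}
\F_0&=\sum_{k\ge2}\frac{2\alpha_k\beta_k-\alpha_k^2-\Theta_k\beta_k^2}{2k(1-\Theta_k)}+O(\Delta^3),\label{eq:FF0}\\
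\F_1&=-\frac12\sum_{k\ge2}\log(1-\Theta_k)+O(\Delta).\label{eq:FF1}
\end{align}
All bounds are uniform in the $\theta_i$.
\end{theorem}

Exact expressions for $\F_0$ and $\F_1$ appear in \eqref{eq:saddle} and \eqref{eq:oneloop}.

Let $L$ be the quantity under the logarithm. Put $r_0=(1-\theta_*)^{1/8}$, so that $\Theta_k\le r_0^{4k}$ for $k\ge2$. Fix $r_0<r<r_*<1$. In the proof, the constants $C,c,c_1$ depend only on these choices.

\subsection{A Gaussian integral}
Let $g_k$ be independent standard complex Gaussian variables, rescaled so that $\E|g_k|^2=k$. Comparing the two sides on products of power sums gives the classical formula $\langle f,h\rangle=\E[f(g)h(\bar g)]$.

When $f$ and $h$ are homogeneous of the same degree, the integrand is invariant under $g_k\mapsto e^{ik\varphi}g_k$. So we may take $g_1=\sqrt n(1+x)$ with $x>-1$. For $k\geq2$ we may also multiply $g_k$ by $\Theta_k^{-1/4}$ in $f$ and $\bar g_k$ by $\Theta_k^{1/4}$ in $h$, because only monomials with equal powers of $g_k$ and $\bar g_k$ contribute.

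Write $g_k=\sqrt{nk}(\xi_k+i\eta_k)$, so that the $\xi_k,\eta_k$ are independent with density proportional to $e^{-n\xi^2}$. Define $t^i_1=t^\nu_1=x$ and, for $k\ge2$,
$$t^i_k=\sqrt k\,\theta_i^{(k-1)/2}\Theta_k^{-1/4}(\xi_k+i\eta_k),\qquad
t^\nu_k=\sqrt k\,\Theta_k^{1/4}(\xi_k-i\eta_k).$$
By homogeneity and \eqref{eq:Sdef},
\begin{equation}\label{eq:gauss}
L=\frac{2n^{n+1}e^{-n}}{n!}\int_{-1}^\infty(1+x)\,e^{-n(2x+x^2)}\,\E\,\Pi\;dx,\qquad
\Pi=(1+x)^{n_0}S_\nu(t^\nu)\prod_iS_{\lambda^i}(t^i).
\end{equation}

Let $y=(x,\xi_2,\eta_2,\xi_3,\dots)$ and
$$|y|_*^2=|x|^2+\sum_{k\ge2}(r_0/r)^k\big(|\xi_k|^2+|\eta_k|^2\big).$$
Since $\theta_i^{k/2}\le\Theta_k^{1/2}$, the Cauchy--Schwarz inequality gives $\|t^i\|,\|t^\nu\|\le C|y|_*$, also for complex $y$.

\subsection{The contribution of large $y$}
\begin{lemma}\label{lem:far}
Suppose that all the diagrams satisfy $d_\lambda^2\ge e^{-\delta|\lambda|}|\lambda|!$. For fixed $\delta,\varrho>0$ and large $n$, the integral of the absolute value in \eqref{eq:gauss} over the set $|y|_*\ge\varrho$ is at most $e^{(3\delta-c_1\varrho^2)n}$.
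\end{lemma}
\begin{proof}
For $\lambda\vdash n$ and any $v>0$, the Cauchy identity gives
$$|s_\lambda(p)|^2\le v^{-n}\exp\sum_kv^k|p_k|^2/k.$$
Also $s_\lambda(\gamma,0,\dots)^2=n^nd_\lambda^2/n!^2\ge e^{(1-2\delta)n}$. With $X=(1+x)^2$ it follows that
$$|S_\lambda(t)|\le\exp\frac n2\Big(2\delta-1-\log v+vX+\sum_{k\ge2}\frac{v^k|t_k|^2}k\Big).$$
Apply this to each diagram, and use $\log X\le vX-1-\log v$ for the factor $(1+x)^{n_0}$. We obtain
$$e^{-n(2x+x^2)}|\Pi|\le\exp n\Big(2\delta-\log v+(v-1)X+\sum_{k\ge2}v^k\sqrt{\Theta_k}\,(\xi_k^2+\eta_k^2)\Big).$$

Choose $0<c\le\frac12$ with $(1+c)r_0\le1$, and take
$$v=1-c\operatorname{sgn}(X-1)\min(|X-1|,1).$$
Then $v^k\sqrt{\Theta_k}\le r_0^k$, and
$$-\log v+(v-1)X\le(v-1)^2+(v-1)(X-1)\le-\tfrac c2x^2 .$$
On the given set we may multiply the integrand by $e^{c_1n(|y|_*^2-\varrho^2)}\ge1$. For small $c_1$ the $x$--integral converges, and the expectation is the convergent product $\prod_k\big(1-r_0^k-c_1(r_0/r)^k\big)^{-1}$. The remaining factors are polynomial in $n$.
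\end{proof}

\subsection{The contribution of small $y$}
Define
$$Q(y)=2x^2+\sum_{k\ge2}\Big((1+\sqrt{\Theta_k})\xi_k^2+(1-\sqrt{\Theta_k})\eta_k^2\Big),$$
$$V(y)=\frac1n\log\Pi-2x+x^2+\sum_{k\ge2}\sqrt{\Theta_k}\,(\xi_k^2-\eta_k^2).$$
By Theorem \ref{thm:S}, on a complex ball $|y|_*<c$ we have $V\sim\sum_gn^{-g}V_g$. Here the $V_g$ are bounded analytic functions of $y$ and of the free cumulants, and $V_g(0)=0$. The terms added to $\frac1n\log\Pi$ cancel the linear term in $x$ and the quadratic terms coming from \eqref{eq:F0}. Hence
\begin{equation}\label{eq:V0}
V_0(y)=\sum_{k\ge2}\frac{\alpha_k\Theta_k^{-1/4}(\xi_k+i\eta_k)+\beta_k\Theta_k^{1/4}(\xi_k-i\eta_k)}{\sqrt k}
+O\big(\Delta|y|_*^2+|y|_*^3\big).
\end{equation}

Let $\kappa>0$ be a small constant, to be fixed below. Choose $\varrho$, and then a bound for $\Delta$, so small that $|V_0|\le\kappa\varrho^2$ for $|y|_*<5\varrho$. Then choose $\epsilon$ so that this bound for $\Delta$ holds and Lemma \ref{lem:far} applies with $\delta=c_1\varrho^2/6$. This is possible by Lemma \ref{lem:close}. By Cauchy's estimates for the norm $|\cdot|_*$,
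\begin{equation}\label{eq:cauchy}
\|V_0'\|\le\kappa\varrho,\qquad\|V_0''\|\le C\kappa\qquad\text{for }|y|_*\le3\varrho.
\end{equation}

Let $\varphi$ be a smooth cutoff depending on $|y|_*/\varrho$, equal to $1$ for $|y|_*\le\varrho$ and to $0$ for $|y|_*\ge2\varrho$. Let $Y$ have independent real Gaussian coordinates with density proportional to $e^{-Q}$. Then $\E e^{c|Y|_*^2}<\infty$ for some $c>0$. From now on $y=Y/\sqrt n$. By \eqref{eq:gauss} and Lemma \ref{lem:far},
\begin{equation}\label{eq:LI}
L=\frac{\sqrt{2\pi n}\,n^ne^{-n}}{n!}\prod_{k\ge2}(1-\Theta_k)^{-1/2}\;\E[\varphi(y)f(y)]+O(e^{-c_1\varrho^2n/2}),
\end{equation}
where $f=(1+x)e^{nV}$.

\subsubsection{The saddle point}
The norm $|\cdot|_*$ is dominated by the $\ell^2$ norm, and the coefficients of $Q$ are bounded away from zero. By \eqref{eq:cauchy}, for small $\kappa$ the equation $Q'(y^*)=V_0'(y^*)$ is a fixed point equation for a contraction of the complex $\ell^2$ ball of radius $\varrho$. Its solution $y^*$ has $\ell^2$ norm at most $C\kappa\varrho$ and depends analytically on the free cumulants. We put
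\begin{equation}\label{eq:saddle}
\F_0=V_0(y^*)-Q(y^*),\qquad\text{so that}\qquad|\F_0|\le C\kappa\varrho^2 .
\end{equation}

To move the integration to this point, consider for $0\le s\le1$
$$I(s)=\E[\varphi(y)f_s(y)],\qquad f_s(y)=f(y+sy^*)\,e^{-n\left(sV_0'(y^*)y+s^2Q(y^*)\right)}.$$
The expression in the last parentheses is $Q(y+sy^*)-Q(y)$. Gaussian integration by parts therefore gives $I'(s)=-\E[(\partial_{y^*}\varphi)f_s]$. On the support of $\varphi$ we have $|f_s|=O(e^{C\kappa\varrho^2n})$. The derivative of $\varphi$ is supported on $|y|_*\ge\varrho$, a set of probability $O(e^{-c\varrho^2n})$. For small $\kappa$, both $I(1)-I(0)$ and the error in \eqref{eq:LI} are thus exponentially small compared with $|e^{n\F_0}|$.

\subsubsection{Expansion at the saddle point}
Put $W(y)=V_0(y^*+y)-V_0(y^*)-V_0'(y^*)y$. By \eqref{eq:cauchy}, $|W(y)|\le C\kappa|y|_*^2$. We have
$$e^{-n\F_0}f_1(y)\sim(1+x^*+x)\exp\Big(nW(y)+\sum_{g\ge1}n^{1-g}V_g(y^*+y)\Big).$$
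Truncate the sum, substitute $y=\hbar Y$, and apply Taylor's formula in $\hbar$. On the support of $\varphi$, each derivative in $\hbar$ is bounded by a polynomial in $|Y|_*$ times $e^{C\kappa|Y|_*^2}$. This is integrable for small $\kappa$, and removing the cutoff from each term costs an exponentially small error. The terms of odd order are odd in $Y$, so they have mean zero. Hence $e^{-n\F_0}I(1)$ has an asymptotic expansion in powers of $1/n$, with coefficients which are bounded and analytic in the free cumulants.

The leading coefficient is $(1+x^*)e^{V_1(y^*)}\,\E e^{W_2(Y)}$, where $W_2$ is the quadratic part of $W$. We fix $\kappa$ so small that, in addition to the earlier requirements, $|\E e^{W_2(Y)}-1|\le\frac12$. Then the leading coefficient is bounded away from zero, so $\mathfrak m>0$. Taking logarithms in \eqref{eq:LI} and using Stirling's series gives the asserted expansion, with
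\begin{equation}\label{eq:oneloop}
\F_1=-\frac12\sum_{k\ge2}\log(1-\Theta_k)+\log(1+x^*)+V_1(y^*)+\log\E e^{W_2(Y)} .
\end{equation}
For actual diagrams the $\F_g$ are real, because $\overline{V_g(x,\xi,\eta)}=V_g(\bar x,\bar\xi,-\bar\eta)$ and the saddle point is unique.

At $\Delta=0$ we have $y^*=0$ and $W_2=0$, which gives \eqref{eq:FF1}. In general $y^*=O(\Delta)$. So, up to $O(\Delta^3)$, the number $\F_0$ is the critical value of the linear form in \eqref{eq:V0} minus $Q$. The contribution of the pair $(\xi_k,\eta_k)$ to this value is
$$\frac{(\alpha_k\Theta_k^{-1/4}+\beta_k\Theta_k^{1/4})^2}{4k(1+\sqrt{\Theta_k})}
-\frac{(\alpha_k\Theta_k^{-1/4}-\beta_k\Theta_k^{1/4})^2}{4k(1-\sqrt{\Theta_k})},$$
which simplifies to the summand in \eqref{eq:FF0}. Theorem \ref{thm:main} is proved. \qed

\subsection{Typical triples}
\begin{corollary}\label{cor:typical}
Let $\lambda,\mu,\nu$ be Plancherel random diagrams of sizes $n_1$, $n_2$, $n=n_1+n_2$, where $n_1/n$ stays away from $0$ and $1$. Then
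$$c^\nu_{\lambda\mu}=(1+o(1))\,\frac{d_\lambda d_\mu d_\nu}{n_1!\,n_2!}
\prod_{k\ge2}\frac1{\sqrt{1-\Theta_k}}\exp\left(n\,\frac{2\alpha_k\beta_k-\alpha_k^2-\Theta_k\beta_k^2}{2k(1-\Theta_k)}\right)$$
in probability, and the logarithm of the product is bounded in probability.
\end{corollary}
\begin{proof}
It suffices to show that $\sqrt n\,\Delta$ is bounded in probability. Apply Theorem \ref{thm:S} with some $r'\in(r_*,1)$ in place of $r$, and with a larger radius in place of $r_*$. Comparing the terms linear in $t$ gives, with probability tending to one,
$$|\hbar^{k+1}\Sigma_k-R_{k+1}|\le Ck\,(r')^{-k}/n\qquad\text{for all }k.$$
By orthogonality of characters, $\E(\hbar^{k+1}\Sigma_k)^2\le k/n$ for $k\ge2$. Summing with the weights $r_*^k$ finishes the proof.
\end{proof}

A typical diagram has $d_\lambda=\sqrt{n!}\,e^{-O(\sqrt n)}$. So almost every triple has $c^\nu_{\lambda\mu}=\binom n{n_1}^{1/2}e^{-O(\sqrt n)}$, which is the estimate proved in \cite{PPY} for the largest coefficient.

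\section{Proofs of technical results}\label{sec:proofs}

It remains to prove Claim \ref{claim}. We first obtain a crude upper bound for $T$. We then control a positive multiple of $\sqrt n$ Taylor coefficients by a differential equation, and combine the two by the Schwarz lemma.

Throughout, $p=(\gamma,0,0,\dots)$. We put
$$\psi(z)=T(z,0),\qquad\psi^*(w)=T(0,w),\qquad\Eu=z\partial_z+w\partial_w.$$
The involution $s_\lambda\mapsto s_{\lambda'}$ gives $\psi^*_\lambda(w)=\psi_{\lambda'}(-w)$. Since $T$ is a function of $z/\gamma$ and $w/\gamma$, equation \eqref{eq:dT} reads
\begin{equation}\label{eq:TODE}
-\hbar\Eu T=(1/z-1/w)\,(T-\psi\psi^*).
\end{equation}
We have $\psi(z)=\sum_jh_j^*(z/\gamma)^j$, where $h^*_j=h_j^*(\lambda)$ are the complete shifted symmetric functions. Their generating series is \cite[Theorem 12.1]{OO}
\begin{equation}\label{eq:OO}
H_\lambda(u):=\sum_{j\ge0}\frac{h_j^*}{u(u-1)\cdots(u-j+1)}=\prod_{\square\in\lambda}\frac{u-c(\square)+1}{u-c(\square)} .
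\end{equation}

\subsection{A crude bound}
\begin{lemma}\label{lem:crude}
For every $\delta>0$ there is $\epsilon>0$ such that all large $\epsilon$--close diagrams satisfy $|T(z,w)e^{-\gamma(z-w)}|\le e^{\delta\gamma}$ for $|z|,|w|\le1$.
\end{lemma}
\begin{proof}
Multiplying the two series and using \eqref{eq:OO}, we get $e^{-\gamma/z}\psi(z)=\sum_{u\in\mathbb Z}(-1/z)^uA(u)$, where
$$A(u)=\frac{\gamma^uH_\lambda(-u-1)}{\Gamma(u+1)}
=\frac{\gamma^u\prod_{j=1}^{\lambda_1}(u+j-\lambda_j')}{\Gamma(u+\lambda_1+1)} .$$
This function vanishes at the integers below $-\lambda_1$. For integers $u\ge3\gamma$ we have $|A(u)|\le\gamma^u/u!\le(e/3)^u$. For real $s,s'$ the second formula gives $|A(s)|\le|A(s+is')|$.

Let $\epsilon\to0$ and $n\to\infty$. By Stirling's formula and \eqref{eq:OO}, locally uniformly in the upper half--plane, $\hbar\log|A(\gamma u)|$ converges to the real part of
$$u-u\log u-\int\frac{\Omega(s)-|s|}{2(u+s)}\,ds=\frac1\zeta-\zeta+u\log\zeta,\qquad\zeta=G_\Omega(u).$$
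The two sides are equal because both have derivative $\log G_\Omega(u)$ and their difference vanishes at infinity. The real part is continuous up to the real axis, zero on $[-2,2]$ and negative on $(2,\infty)$. Bounding $A$ by its values on a horizontal line of small height gives $\sum_{u\in\mathbb Z}|A(u)|\le e^{\delta\gamma/3}$ for small $\epsilon$. The same bound holds for $\lambda'$, that is, for the Laurent coefficients of $e^{\gamma/w}\psi^*(w)$.

Put $\widetilde T=e^{-\gamma(1/z-1/w)}T$. By \eqref{eq:TODE},
$$\Eu\widetilde T=\gamma\,(1/z-1/w)\cdot e^{-\gamma/z}\psi(z)\cdot e^{\gamma/w}\psi^*(w).$$
So on the torus $|z|=|w|=1$ the terms of $\widetilde T$ of nonzero total degree contribute at most $2\gamma e^{2\delta\gamma/3}$. The part of total degree zero is the eigenvalue on $s_\lambda$ of the zero mode of the vertex operator
$$\exp\Big(\sum_k(w^{-k}-z^{-k})\frac{p_k}k\Big)\exp\Big(\sum_k(z^k-w^k)\frac{\partial}{\partial p_k}\Big).$$
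This eigenvalue is $1+(q-1)(1-q^{-1})\sum_{\square\in\lambda}q^{c(\square)}$ with $q=z/w$, see \cite{LT}. Its modulus is at most $1+4n$. Finally $|\widetilde T|=|Te^{-\gamma(z-w)}|$ on the torus, and the maximum principle applies.
\end{proof}

\subsection{A system of differential equations}
In this subsection all functions are formal power series. Put
$$U(z)=\hbar\Eu\log\psi(z),\qquad U^*(w)=-\hbar\Eu\log\psi^*(w).$$
For a corner of content $y$, let $\psi_y$ be the analogue of $\psi$ for $\lambda-y$, with the same $\gamma$. The Pieri rule $\partial s_\lambda=\sum_ys_{\lambda-y}$ and homogeneity give
$$\sum_yq_y\psi_y=\psi-\hbar^2\Eu\psi .$$
By \eqref{eq:OO}, $(u-y+1)H_{\lambda-y}(u)=(u-y)H_\lambda(u)$. Comparing coefficients gives
$$h^*_{j+1}(\lambda-y)+(j-y)\,h_j^*(\lambda-y)=h^*_{j+1}(\lambda)+(j-1-y)\,h^*_j(\lambda),$$
that is, $(\gamma/z+\Eu-y)(\psi-\psi_y)=\psi$. So $g=\gamma(1-\psi_y/\psi)$ is the power series solution of
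$$(1/z+U-\hbar y+\hbar\Eu)\,g=1,$$
and $U$ is the average of these solutions with the weights $q_y$.

Fix radii $r_2<r_3<r_4<r_*$, and $v_0<1$ with $v_0r_3>r_2$. The coefficients of $g$ are polynomials in $\hbar y$. By \eqref{eq:cotransition} and the substitution $u=K(\zeta)$, every polynomial $P$ satisfies
$$\sum_yq_yP(\hbar y)=\langle P(K(\zeta))\rangle,\qquad\text{where}\qquad
\langle h\rangle:=-\oint_{|\zeta|=r_4}h(\zeta)R(\zeta)K'(\zeta)\,d\zeta .$$
Let $g_\zeta$ be the solution with $K(\zeta)$ in place of $\hbar y$. Passing to $\lambda'$ gives a similar series $g^*_\zeta(w)$, with the sign of $\hbar\Eu$ reversed. Dividing \eqref{eq:TODE} by $\psi\psi^*$ gives an equation for $a$. Altogether, with $U=\langle g\rangle$ and $U^*=\langle g^*\rangle$,
\begin{equation}\label{eq:system}
\begin{aligned}
g_\zeta-z+z\big[(U-K(\zeta))g_\zeta+\hbar\Eu g_\zeta\big]&=0,\\
g^*_\zeta-w+w\big[(U^*-K(\zeta))g^*_\zeta-\hbar\Eu g^*_\zeta\big]&=0,\\
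a-1+\frac{zw}{w-z}\big[(U-U^*)a+\hbar\Eu a\big]&=0 .
\end{aligned}
\end{equation}

Set $w=vz$ with $|v|=v_0$. We view $f=(g,g^*,a)$ as a power series in $z$ whose coefficients are triples of continuous functions of $(\zeta,v)$, with the supremum norm. Then $\Eu=z\partial_z$, and \eqref{eq:system} takes the form
\begin{equation}\label{eq:abstract}
\mathcal P(z,f,\RR)+\hbar z\mathcal Q\,\Eu f=0 .
\end{equation}
Here $\mathcal Q$ is a bounded operator and $\mathcal P$ is a continuous polynomial map with $\mathcal P(0,f,\RR)=f-(0,0,1)$. The equation determines the coefficients of $f$ one after another.

\subsection{The low Taylor coefficients}
For $\hbar=0$ and small $\RR$, the solution $f_0$ of \eqref{eq:abstract} is
$$g_\zeta=\frac1{K(z)-K(\zeta)},\qquad g^*_\zeta=\frac1{K(w)-K(\zeta)},\qquad
a=\frac{1/z-1/w}{K(z)-K(w)} .$$
Indeed, the residue at $\zeta=z$ gives $U=R(z)$, and similarly $U^*=R(w)$.

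The derivative $\mathcal L(z)=\partial_f\mathcal P(z,f_0,\RR)$ is block triangular. At $\RR=0$ its first diagonal block is
$$h\mapsto(1-z\zeta)(1-z/\zeta)\,\big(h+g_\zeta^2\langle h\rangle\big).$$
This is invertible for $|z|<r_4$, because $1+\langle g^2\rangle=1/(1-z^2)$. The second block is the same with $w$ in place of $z$, and the third is multiplication by $1-zw$. Hence, for $\RR$ in a small ball, $f_0$ and $\mathcal L^{-1}$ are bounded and analytic on a disc of radius larger than $r_3$.

Substituting $\sum_j\hbar^jf_j$ into \eqref{eq:abstract} now determines the $f_j$ recursively. They are analytic in $\RR$, and in $z$ on the same disc. For $f=\sum_kf^{(k)}z^k$ put $\|f\|=\sum_k\|f^{(k)}\|r_3^k$. In this norm the partial sum $\sum_{j<J}\hbar^jf_j$ solves \eqref{eq:abstract} up to an error $O(\hbar^J)$.

Let $m=\lfloor\kappa_0\gamma\rfloor$, where $\kappa_0>0$ is a small constant. We work modulo $z^{m+1}$, where the operator $\hbar\Eu$ has norm at most $\kappa_0$. For small $\kappa_0$ the map
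$$f\mapsto f-\mathcal L^{-1}\big(\mathcal P(z,f,\RR)+\hbar z\mathcal Q\,\Eu f\big)$$
is $\frac12$--Lipschitz on a ball of fixed radius around $f_0$. It moves the partial sum by $O(\hbar^J)$, so it has a fixed point within $O(\hbar^J)$ of that sum. By uniqueness of the formal solution, the fixed point is the Taylor polynomial $f^{[m]}$ of the true solution. Truncating $f_j$ changes it by an exponentially small amount. Therefore
\begin{equation}\label{eq:lowcoef}
f^{[m]}\sim\sum_j\hbar^jf_j\qquad\text{uniformly for }|z|\le r_3 .
\end{equation}
Note that $\kappa_0$ does not depend on $\epsilon$.

\subsection{Proof of Claim \ref{claim}}
Let $U^{[m]},U^{*[m]},a^{[m]}$ be the Taylor polynomials of total degree $m$. Let $\mathcal D$ be the polydisc $|z|\le r_3$, $|w|\le v_0r_3$. By \eqref{eq:lowcoef} and the maximum principle, on $\mathcal D$ these polynomials differ from $z$, $w$ and $1/(1-zw)$ by $O(\|\RR\|+\hbar)$. Hence
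$$\Psi(z,w)=a^{[m]}(z,w)\exp\Big(\gamma\int_0^zU^{[m]}(s)\frac{ds}s-\gamma\int_0^wU^{*[m]}(s)\frac{ds}s\Big)$$
has no zeros in $\mathcal D$. By Lemmas \ref{lem:close} and \ref{lem:crude}, for any $\delta>0$ we can choose $\epsilon$ so that $|T/\Psi-1|\le e^{\delta\gamma}$ on $\mathcal D$ for large $n$.

By construction $T/\Psi-1$ has no terms of total degree at most $m$. Fix $\sigma<1$ with $\sigma v_0r_3>r_2$, and take $\delta=\frac12\kappa_0\log(1/\sigma)$. The Schwarz lemma, applied on lines through the origin, gives
$$|T/\Psi-1|\le e^{\delta\gamma}\sigma^{m+1}\le e^{-\delta\gamma}\qquad\text{on }\sigma\mathcal D .$$
So $T$ has no zeros in $\sigma\mathcal D$. On any smaller polydisc, $a$ and $U$ differ from $a^{[m]}$ and $U^{[m]}$ by exponentially small errors.

The expansion \eqref{eq:lowcoef} for $a^{[m]}$ holds on the distinguished boundary of $\mathcal D$. Applying Cauchy's integral formula to it term by term gives an expansion of $a$ on a bidisc of radius slightly larger than $r_2$. Its coefficients are analytic in $z$, $w$ and $\RR$, and its leading term at $\RR=0$ is $1/(1-zw)$. Taking the logarithm gives the expansion of $\ell^{\rm in}$. Finally,
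$$b(z)=\hbar\,\partial_z\log T(z,w)\big|_{w=z}=\frac{U(z)}z+\hbar\,\partial_z\ell^{\rm in}(z,w)\big|_{w=z}$$
has an expansion with leading term $R(z)/z$. \qed

\section{Final remarks}\label{sec:final}

\subsection{Connection with earlier methods}
The closest analogue of Theorem \ref{thm:S} is Novak's theorem \cite{No} on the topological expansion of the Harish-Chandra--Itzykson--Zuber integral at small complex coupling. Asymptotics of normalized Schur functions in a bounded number of variables were developed by Gorin and Panova \cite{GP}, and Ahn \cite{Ahn} used a two--point kernel similar to $T$ to study the edge in tensor products. Passing from the Fay identity to first--order equations is familiar from the dispersionless KP hierarchy \cite{TT}. The feature of \eqref{eq:flow} that we exploit is that it is first order before any limit is taken. A single application of the Cauchy--Kovalevskaya theorem then controls all genera.

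\subsection{The hypotheses}
The condition on the first row and column cannot be omitted. A single long row is invisible in the uniform norm of the profile, while $c^\nu_{\lambda\mu}=0$ as soon as $\nu_1>\lambda_1+\mu_1$. We have not tried to compute an admissible value of $\epsilon$. The expansions are asymptotic in $n$, and we make no claim that the sum over $g$ converges.

\subsection{Other shapes}
Our results do not cover triples far from the curve $\Omega$. The main obstacle is Lemma \ref{lem:far}. It rests on the Cauchy identity, which is sharp on the exponential scale only for diagrams of nearly maximal dimension. We expect an expansion of the form \eqref{eq:intro} near other triples in which $\nu$ is a sufficiently regular free convolution of $\lambda$ and $\mu$, but this remains open.

\end{document}
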